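\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem~\ref{thm: main}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IT}{\mathbb T}
\newcommand{\hT}{\hat{\mathbb T}}
\newcommand{\ko}{\mathcal O}
\newcommand{\ke}{\mathcal E}
\newcommand{\kn}{\mathcal N}
\newcommand{\isom}{\cong}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}

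\title{Exotic complex structures on $\IC\IP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We adapt the recent constructions of complex structures on $S^6$ to an automorphism of a K3 surface and use the outcome to construct non-K\"ahler complex structures on the differentiable manifold underlying $\IC\IP^4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite[Problem~28]{Hir54} Hirzebruch asked for the complex structures on the manifold underlying $\IP^n=\IC\IP^n$. The first thing to decide is whether there is any besides the standard one. By the work of Hirzebruch and Kodaira \cite{HK57} and of Yau \cite{Yau77}, such an \emph{exotic} structure cannot be K\"ahler, and none exists for $n\leq2$.

The first examples came with the complex structure on $S^6$ from \cite{Alp26}, which was explained geometrically by Engel \cite{Eng26} and carried over to another elliptic surface by Liu and Rollenske \cite{LR26}. As Hirzebruch had observed, blowing up a point of a complex six-sphere gives an exotic $\IP^3$; further ones are in \cite{LLZ26, Via26}. Liu, Xia and Xu then showed that the Hilbert square of a complex six-sphere is an exotic $\IP^6$ \cite{LXX26}. Their survey \cite[Section~2]{LXX26} lists all other dimensions $n\geq4$ as open. We settle the lowest of these.

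\begin{mainthm}
For every $u$ in a sufficiently small punctured disc there is a compact complex fourfold $Z(u)$ which is diffeomorphic to $\IP^4$ and whose first Chern class generates $H^2(Z(u),\IZ)$. In particular, $Z(u)$ is not K\"ahler, and it is neither biholomorphic nor deformation equivalent to $\IP^4$. The $Z(u)$ represent uncountably many biholomorphism classes.
\end{mainthm}

Up to sign, the first Chern class of an almost complex structure on $\IP^4$ is $1$, $5$ or $25$ times a generator \cite{Tho74, LW90}. So far only the value $5$ was known to be realised by a complex structure.

The idea we take from \cite{Eng26, LR26} is the following. Let $t$ be an automorphism of a surface and $M$ a line bundle such that $M$ and $t^*M$ differ by an effective divisor. Away from that divisor, $t$ lifts to a contraction of the $\IC^*$-bundle $M^\times$. The quotient can be completed to a compact threefold, and a logarithmic transformation removes its fundamental group. In those papers $t$ is a translation on a rational elliptic surface. We use instead an automorphism of positive entropy of a K3 surface, found by McMullen \cite{McM16}, and perform the logarithmic transformation at a fixed point.

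What we gain is a homotopy six-sphere $Y$ containing a Hopf surface $G$. The homology of $G$ is so small that a conic bundle over $Y$ with discriminant $G$ can have the integral homology of $S^2\times S^6$. We construct such a conic bundle which contains a rational curve with normal bundle $\ko(-1)^{\oplus3}$. Replacing this curve by a plane gives $Z(u)$. A circle action survives all these steps, and it allows us to identify the smooth structure.

\begin{rem}
Several other ingredients have precedents. Surgeries between elliptic curves and Hopf surfaces in threefolds go back to Tsuji \cite{Tsu84}, see also Kato \cite{Kat82}; we need a version that does not assume a linear neighbourhood. Closing up a cobordism of circle bundles into a loop is how McDuff \cite{McD88} and Tolman \cite{Tol17} built non-Hamiltonian circle actions, the latter with K3 surfaces as quotients. A flop between complex structures on $S^2\times S^4$ and on $\IP^3$ appears in \cite{LLZ26}, and a flop of the same kind produces the hyperplane of our fourfold.
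\end{rem}

\subsection{AI use disclosure}
This paper was written by an AI system. Apart from the results quoted from the literature, it uses no machine computation.

\subsection{Notations}
\begin{itemize}
\item $\IT$ and $\hT$ are two copies of the unit circle, related by the double cover $\hT\to\IT$, $\lambda\mapsto\lambda^2$. A circle action is \emph{semifree} if it is free outside its fixed locus.
\item A coordinate $c$, and the corresponding tangent direction, has \emph{weight} $j$ if $c(\lambda\cdot x)=\lambda^jc(x)$.
\item Projective bundles parametrise lines, and $\kn$ denotes a normal bundle.
\item $U$ is the hyperbolic plane, root lattices are negative definite, and $\Phi_m$ is the $m$-th cyclotomic polynomial.
\end{itemize}

\section{Construction of the fourfolds}

\subsection{The underlying K3 surface and line bundles}

Let $\lambda_{18}=1.18836\ldots$ be the smallest Salem number of degree $18$. Its minimal polynomial is
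\[
F=x^{18}-x^{17}+x^{16}-x^{15}-x^{12}+x^{11}-x^{10}+x^9-x^8+x^7-x^6-x^3+x^2-x+1 .
\]
By \cite[Theorem~1.2]{McM16} there is a complex projective K3 surface $S$ with an automorphism $t$ of entropy $\log\lambda_{18}$, that is, $\lambda_{18}$ is the spectral radius of $t^*$ on $H^2(S,\IZ)$. We fix such a pair.

\begin{prop}\label{prop: surface facts}
The characteristic polynomial of $t^*$ is $F$ on $\Pic(S)$ and $F\Phi_{12}$ on $H^2(S,\IZ)$. Moreover:
\begin{enumerate}
\item The maps $1-t^*$ and $1+t^*$ are invertible on $H^2(S,\IZ)$ and on $\Pic(S)$.
\item The automorphism $t$ has a fixed point $p$.
\item There is an elliptic fibration $\pi\colon S\to\IP^1$ with a zero section, a fibre of type $\mathrm{II}^*$ and a non-zero section $P$.
\end{enumerate}
\end{prop}

\begin{proof}
The characteristic polynomial on $H^2(S,\IZ)$ is $FQ$, where $Q$ has degree four and is a product of cyclotomic polynomials \cite[Section~3]{McM02}. Since $S$ is projective, $t^*$ has finite order on the transcendental lattice \cite[Chapter~3]{Huy16}. Hence $\Lambda=\ker F(t^*)$ lies in $\Pic(S)$, and it has signature $(1,17)$. For $\zeta=e^{2\pi i/m}$ we compute
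\[
\begin{array}{@{}cccccc@{}}
\toprule
m&1,2,3,4,6&5&10&8&12\\
\midrule
\zeta^{-9}F(\zeta)&-1&(3-\sqrt5)/2&(3+\sqrt5)/2&2\sqrt2-1&5-2\sqrt3\\
|\mathrm{Res}(F,\Phi_m)|&1&1&1&7^2&13^2\\
\bottomrule
\end{array}
\]
Suppose that $Q\neq\Phi_8,\Phi_{12}$. Then $\mathrm{Res}(F,Q)=\pm1$, so $\Lambda$ is an orthogonal summand of $H^2(S,\IZ)$ and $\Lambda\isom U\oplus E_8^{\oplus2}$. No ample class is orthogonal to a root, so the ample cone projects into a single Weyl chamber of $\Lambda$, and $t^*$ preserves this chamber. By a theorem of Vinberg the symmetry group of the chamber is finite \cite[Chapter~27]{CS99}, a contradiction. The case $Q=\Phi_8$ is impossible as well: for an isometry of an even unimodular lattice, the absolute value of the characteristic polynomial at $1$ is a square \cite[Theorem~6.1]{GM02}, whereas $|F(1)\Phi_8(1)|=2$. Thus $Q=\Phi_{12}$, and since this polynomial is irreducible, $\Pic(S)=\Lambda$.

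Now (i) holds because $F$ and $\Phi_{12}$ take the values $\pm1$ at $\pm1$, and (ii) holds because the Lefschetz number of $t$ is $3$.

The discriminant group of $\Pic(S)$ is isomorphic to that of the transcendental lattice. So it is generated by four elements and annihilated by $\mathrm{Res}(F,\Phi_{12})=13^2$. By \cite[Corollary~1.13.5]{Nik80}, an even hyperbolic lattice whose discriminant group has $l$ generators splits off $E_8$ if its rank is at least $9+l$, and splits off $U$ if its rank is at least $3+l$. Hence $\Pic(S)\isom U\oplus E_8\oplus\Lambda'$, where $\Lambda'$ has rank six and its determinant is a power of $13$. This decomposition yields an elliptic fibration with a section and a fibre of type $\mathrm{II}^*$, whose Mordell--Weil group is the quotient of $\Lambda'$ by the span of its roots \cite[Chapters~11 and~14]{Huy16}. The determinant of a root lattice of rank six has a prime factor at most $7$, so this quotient is not zero.
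\end{proof}

\begin{prop}\label{prop: curve}
There is a smooth rational curve $C\subset S$ with $p\notin C$ such that $C$ and $t^{-1}(C)$ meet transversally in at least one point $x_*$.
\end{prop}

\begin{proof}
Near a smooth fibre write $S$ as a family $\IC/(\IZ+\omega(b)\IZ)$ and $P(b)=\alpha_1(b)+\alpha_2(b)\omega(b)$, with real-valued, real-analytic functions $\alpha_i$. If both were constant, then $P$ would define a monodromy invariant point of the real torus underlying the fibre. But the monodromy at the $\mathrm{II}^*$-fibre fixes only the origin. So the $\alpha_i$ are not both constant, and in particular $P$ has infinite order. Let $g$ be the translation by $P$. After replacing $P$ by a multiple, $p$ is either fixed by $g$ or has an infinite orbit.

Some component of the $\mathrm{II}^*$-fibre avoids $p$. Its orbit under $t$ is infinite, because $F$ has no cyclotomic factor. So this orbit contains a smooth rational curve $C'$ which avoids $p$ and is not contained in a fibre. The curve $C'$ meets the fibre through $p$ in a finite set, hence $p\notin g^n(C')$ for all large $n$.

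Call a point of $\IP^1$ good if the fibre over it is smooth, $C'$ is unramified over it, and $(d\alpha_1,d\alpha_2)\neq0$ there. Good points form a dense open set. Let $b=0$ be good, let $c(b)$ be a local branch of $C'$, and put
\[
\gamma(b)=P(b)-\alpha_1(0)-\alpha_2(0)\omega(b).
\]
This function is holomorphic with $\gamma(0)=0$ and $\gamma'(0)\neq0$. The curve $g^n(C')$ contains the graph of
\[
c(b)+n\gamma(b)+\{n\alpha_1(0)\}+\{n\alpha_2(0)\}\,\omega(b),
\]
where braces denote fractional parts. Substitute $b=\zeta/n$. Along a subsequence of any given sequence of integers $n\to\infty$, the resulting maps from larger and larger discs to $g^n(C')$ converge locally uniformly to the universal covering $\zeta\mapsto\gamma'(0)\zeta+\mathrm{const}$ of the fibre over $0$.

The class of a fibre is not $t^*$-invariant, so $d\pi$ and $d(\pi\circ t)$ are independent on a dense open set. Choose $x$ in this set with $\pi(x)$ and $\pi(t(x))$ good. Along a subsequence, $g^n(C')$ and $t^{-1}g^n(C')$ contain discs converging to the fibres of $\pi$ and of $\pi\circ t$ near $x$. These fibres are transversal at $x$, so $C=g^n(C')$ has the required properties for a suitable large $n$.
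\end{proof}

By Proposition~\ref{prop: surface facts}\,(i) there are line bundles $M$ and $H$ on $S$ with
\begin{equation}\label{eq: line bundles}
t^*M\otimes M^{-1}\isom\ko_S(C),\qquad H\otimes t^*H\isom t^*M .
\end{equation}
Let $\phi\colon M\to t^*M$ be a homomorphism with divisor $C$. From $(t^*M)^2=M^2$ we get $C\cdot(t^*M+M)=0$. Together with $C^2=-2$ this gives
\begin{equation}\label{eq: degrees}
t^*M\cdot C=-1,\qquad M\cdot C=1.
\end{equation}

\subsection{The threefold $X(u)$ and its double cover}

Fix a Hermitian metric on $M$ and a number $u\in\IC^*$ so small that $|u\phi|<\frac14$ on $S$. We omit $u$ from the notation until Section~\ref{sec: conclusions}. As in \cite[Section~2.2]{LR26}, we want to divide $M^\times$ by the contraction
\[
\tau(x,m)=\bigl(t(x),u\phi_x(m)\bigr).
\]
Since $C$ is not invariant under $t$, we work with a fundamental domain, which we complete over $C$. Put
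\[
W=\bigl\{(x,v,w): x\in S,\ v\in M_{t(x)},\ w\in M_x^{-1},\ vw=u\phi_x,\ |v|<2,\ |w|<2\bigr\}.
\]
This is a smooth threefold, because $C$ is smooth. The collars $\{|v|>\frac12\}$ and $\{|w|>\frac12\}$ are disjoint, and
\begin{equation}\label{eq: gluing}
(x,v,w)\longmapsto\bigl(t(x),\,u\phi_{t(x)}(v),\,v^{-1}\bigr)
\end{equation}
maps the first biholomorphically onto the second. In terms of $m=w^{-1}$ this map is $\tau$.

Let $X$ be obtained by gluing $W$ to itself via \eqref{eq: gluing}. Let $\tilde X$ be obtained from two copies $W_0$, $W_1$ of $W$ by gluing the first collar of each copy to the second collar of the other. Exchanging the copies defines a free involution $\iota$ with $\tilde X/\iota=X$. The action $\lambda\cdot(x,v,w)=(x,\lambda v,\lambda^{-1}w)$ of $\IT$ commutes with the gluing.

\begin{prop}\label{prop: construction X}
The spaces $X$ and $\tilde X$ are compact complex threefolds, and the following hold.
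\begin{enumerate}
\item The action of $\IT$ is semifree. Its fixed locus in $X$ is a copy of $C$, and its fixed locus in $\tilde X$ consists of two copies $C_i\subset W_i$. Their normal bundles are $\ko(-1)\oplus\ko(-1)$, with weights $1$ and $-1$.
\item The orbit spaces $X/\IT$ and $\tilde X/\IT$ are the mapping tori of $t$ and of $t^2$.
\item There is a $\IT$-equivariant holomorphic line bundle $L$ on $\tilde X$ with weight $0$ along $C_0$ and weight $1$ along $C_1$.
\item There is an invariant smooth rational curve $\Gamma\subset\tilde X$, joining $C_0$ to $C_1$, with normal bundle $\ko(-1)\oplus\ko(-1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Both spaces arise from copies of the compact manifold $\{|v|,|w|\leq1\}$ by identifying boundary components. The map
\[
(x,v,w)\longmapsto\Bigl(x,\frac{|v|^2-|w|^2}{1-|u\phi_x|^2}\Bigr)
\]
identifies the orbit space of this manifold with $S\times[-1,1]$, which proves (ii). The fixed locus in $W$ is $\{v=w=0\}$, with normal bundle $(t^*M\oplus M^{-1})|_C$. So (i) follows from \eqref{eq: degrees}.

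For (iii), take the pullback of $H^{-1}$ on $W_0$, and the pullback of $H$, twisted by the character of weight one, on $W_1$. By \eqref{eq: line bundles}, multiplication by $v$ on the first collar of $W_0$ and by $v^{-1}$ on the first collar of $W_1$ defines equivariant isomorphisms $H^{-1}\to t^*H$ and $H\to t^*H^{-1}$. They glue the two pieces to $L$.

For (iv), trivialise $M$ near $x_*$, $t(x_*)$ and $t^2(x_*)$. By Proposition~\ref{prop: curve}, $\sigma_0=u\phi$ and $\sigma_1=u\phi\circ t$ are coordinates on $S$ at $x_*$. Write $v',w'$ for the fibre coordinates on $W_1$. Then $(v,w,\sigma_1)$ are coordinates on $W_0$ over a neighbourhood of $x_*$, and $(w',\sigma_0,v')$ are coordinates on $W_1$ over a neighbourhood of $t(x_*)$. The gluing is
\begin{equation}\label{eq: chart Gamma}
w'=v^{-1},\qquad \sigma_0=vw,\qquad v'=v\sigma_1 .
\end{equation}
These are the transition functions of $\ko(-1)^{\oplus2}$, and we let $\Gamma$ be the zero section. The curve $C_0$ is the $\sigma_1$-axis in the first chart, and $C_1$ is the $\sigma_0$-axis in the second.
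\end{proof}

\subsection{Logarithmic transformation at the fixed point}

The annulus over $p$ closes up to an elliptic curve $E\subset X$. Its preimage $\tilde E\subset\tilde X$ is disjoint from $C_0$, $C_1$ and $\Gamma$. Choose coordinates $x\in\IC^2$ centred at $p$ and a frame of $M$ near $p$, and write
\[
u\phi_x=\exp\bigl(-2\pi i(1+\delta(x))/\varpi\bigr),\qquad m=\exp(-2\pi is/\varpi),
\]
where $\operatorname{Im}\varpi>0$ and $\delta$ is holomorphic with $\delta(0)=0$. Then the germ of $X$ along $E$ is the quotient of the germ of $\IC^2\times\IC$ along $\{0\}\times\IC$ by $s\mapsto s+\varpi$ and
\[
\tau(x,s)=\bigl(t(x),s+1+\delta(x)\bigr).
\]
For $\tilde X$ we use $\tau^2$ in place of $\tau$. The circle acts by adding real multiples of $\varpi$ to $s$.

Choose a matrix $A$ with $e^A=dt_p$ and put $c=|\varpi|\,\|A\|/(\pi\operatorname{Im}\varpi)$. Fix an integer $N$ with $2N>3c+11$, and set
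\begin{equation}\label{eq: B}
\beta=e^{\pi i\varpi},\qquad B=e^{-\varpi(2\pi iN+A)} .
\end{equation}
Then $|\beta|<1$ and $\|B^{-1}\|\leq|\beta|^{2N-c}<1$. Therefore
\[
\Omega=\bigl((\IC^2\setminus\{0\})\times\IC\bigr)\big/\bigl\langle(y,z)\mapsto(By,\beta z)\bigr\rangle
\]
is the total space of a line bundle over the Hopf surface $G=(\IC^2\setminus\{0\})/\langle B\rangle$.

\begin{prop}\label{prop: log transform}
There is a compact complex threefold $\tilde Y$ which contains $G$ with normal bundle $\Omega$ and satisfies $\tilde Y\setminus G=\tilde X\setminus\tilde E$. Moreover:
\begin{enumerate}
\item The circle action, the involution $\iota$ and the equivariant line bundle $L$ extend holomorphically to $\tilde Y$.
\item The fixed locus of $\iota$ is $G$. There is a diffeomorphism $G\isom S^3\times S^1$ under which $\IT$ acts freely, rotating the second factor.
\item A meridian of $G$ in $\tilde Y$ runs once around the base circle of the mapping torus $\tilde X/\IT$. The same holds for $\tilde Y/\iota$ and $X/\IT$.
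\end{enumerate}
\end{prop}

\begin{proof}
We first glue in $G$ differentiably and then extend the complex structure.

Write $s=r+\eta\varpi$ with $r,\eta\in\IR$. There are holomorphic germs $\rho_r(\xi)=O(|\xi|^2)$ and $\kappa_r(\xi)=O(|\xi|)$ at $0\in\IC^2$, depending smoothly on $r$, such that
\[
\psi(\xi,s)=\bigl(e^{rA}(\xi+\rho_r(\xi)),\ s+\kappa_r(\xi)\bigr)
\]
satisfies $\psi(\xi,s+1)=\tau\psi(\xi,s)$. Indeed, take both to be zero for $r$ near $0$. The equation then determines them for $r$ near $1$. Interpolate with a cut-off function, and use the equation to extend to all $r$. For small $\varepsilon$, the map $\psi$ induces a diffeomorphism from $\{|\xi|<2\varepsilon\}\times\IC/(2\IZ+\varpi\IZ)$ onto a neighbourhood of $\tilde E$.

Now put
\[
z=e^{\pi is},\qquad y=z^{-2N}e^{-\eta\varpi A}\xi .
\]
The translation by $\varpi$ becomes $(y,z)\mapsto(By,\beta z)$. So these formulas identify $\{\xi\neq0\}$ with $\Omega\setminus G$. We have
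\begin{equation}\label{eq: growth}
\|e^{\pm\eta\varpi A}\|\leq\max\bigl(|z|^{c},|z|^{-c}\bigr).
\end{equation}
Restricting $y$ to a compact fundamental shell of $B$, we see that $|\xi|$ extends by zero to a continuous proper function on $\Omega$. We obtain a compact differentiable manifold $\tilde Y$ by replacing $\{|\xi|\leq\varepsilon\}\subset\tilde X$ with $\{|\xi|\leq\varepsilon\}\subset\Omega$.

On $\Omega$ the involution is $(y,z)\mapsto(y,-z)$, and the circle acts by
\[
(y,z)\longmapsto\bigl(e^{-\theta\varpi(2\pi iN+A)}y,\ e^{\pi i\theta\varpi}z\bigr),\qquad\theta\in\IR/\IZ .
\]
Since $2N>c$, the norm $|y|$ grows exponentially and strictly with $\theta$, which proves (ii). Along a meridian, $r$ increases by $2$ in $\tilde Y$ and by $1$ in $\tilde Y/\iota$, which proves (iii).

Let $J$ be the complex structure of $\tilde X\setminus\tilde E$ and let $J_0$ be that of $\Omega$. If $(\hat x,\hat s)=\psi(\xi,s)$, then $\hat y=e^{-\hat s(2\pi iN+A)}\hat x$ and $\hat z=e^{\pi i\hat s}$ are local $J$-holomorphic coordinates. Explicitly,
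\[
\hat y=e^{-\kappa_r(\xi)(2\pi iN+A)}\bigl(y+z^{-2N}e^{-\eta\varpi A}\rho_r(\xi)\bigr),\qquad
\hat z=e^{\pi i\kappa_r(\xi)}z .
\]
Let $y$ be bounded, $-1\leq r\leq3$ and $z\to0$. By \eqref{eq: growth}, the function $\xi=z^{2N}e^{\eta\varpi A}y$ and each of its derivatives with respect to $y,r,\eta$ is $O(|z|^{2N-c})$. As $\rho_r$ vanishes to second order, $\hat y-y$ and $\hat z-z$ are $O(|z|^{2N-3c})$, again with all such derivatives. Each derivative with respect to $z$ or $\bar z$ costs a factor $|z|^{-1}$. By the choice of $N$, the tensor $J-J_0$ and its derivatives up to order ten tend to zero along $G$.

Hence $J$ extends to an almost complex structure of class $C^{10}$ on $\tilde Y$, whose Nijenhuis tensor vanishes by continuity. By the Newlander--Nirenberg theorem \cite{NN57, NW63}, it is induced by a holomorphic atlas with charts of class at least $C^2$. Since $J$ and $J_0$ have the same $1$-jet along $G$, the surface $G$ is a complex submanifold, with the same complex structure and normal bundle as in $\Omega$. The circle action and $\iota$ preserve $J$ by continuity.

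The same argument applies to the total space of $L$. Near $\tilde E$ we may use $\IT$-invariant frames of $L$, so its total space is described by one more coordinate $\hat\zeta$. This coordinate is unchanged by $s\mapsto s+\varpi$, and $\tau^2$ multiplies it by $e^{\chi(x)}$ for some holomorphic function $\chi$. Extend $\psi$ by
\[
\hat\zeta=\zeta\exp\bigl(\tfrac12\chi(0)s+l_r(\xi)\bigr),
\]
where $l_r(\xi)=O(|\xi|)$ is chosen by interpolation so that $s\mapsto s+2$ corresponds to $\tau^2$. Translation by $\theta\varpi$ multiplies $\zeta$ by $e^{-\chi(0)\theta\varpi/2}$. Thus the coordinates $(y,z,\zeta)$ extend $L$ across $G$ as a smooth equivariant line bundle. The holomorphic coordinate $\hat\zeta e^{-\chi(0)\hat s/2}$ equals $\zeta\exp(l_r(\xi)-\frac12\chi(0)\kappa_r(\xi))$, so its difference from $\zeta$ satisfies the estimates above. Therefore the complex structure of the total space extends too. The projection and the linear operations are holomorphic by continuity, which completes the proof of (i).
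\end{proof}

We put $Y=\tilde Y/\iota$. This is a compact complex threefold with a semifree action of $\IT$ whose fixed locus is $C$. The quotient map $q\colon\tilde Y\to Y$ is a double cover, and we denote its branch divisor also by $G$.

\begin{cor}\label{cor: spheres}
The orbit spaces $Y/\IT$ and $\tilde Y/\IT$ are homotopy five-spheres, and $Y$ is a homotopy six-sphere.
\end{cor}

\begin{proof}
Let $\Sigma$ be one of the two orbit spaces. It is a closed five-manifold, since the normal slice to a fixed curve has quotient $\IC^2/\IT\isom\IR^3$. The complement $\Sigma^\circ$ of the three-sphere $G/\IT$ is the mapping torus of $t$, respectively $t^2$, on $S\setminus\{p\}$. Thus $\pi_1(\Sigma^\circ)=\IZ$, generated by a meridian, and $\Sigma$ is simply connected. The Wang sequence and Proposition~\ref{prop: surface facts}\,(i) give $H_2(\Sigma^\circ)=0$. In the exact sequence
\[
0=H_2(\Sigma^\circ)\longrightarrow H_2(\Sigma)\longrightarrow H_2(\Sigma,\Sigma^\circ)\longrightarrow H_1(\Sigma^\circ)
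\]
the last map is an isomorphism $\IZ\to\IZ$. So $H_2(\Sigma)=0$, and by Poincar\'e duality $\Sigma$ is a homotopy sphere.

The complement of $C$ in $Y/\IT$ is simply connected, and by Alexander duality the inclusion of a small linking two-sphere is a homology equivalence. Over this sphere, the circle bundle $Y\setminus C$ restricts to the Hopf bundle. Hence $Y\setminus C$ is simply connected, and by the Gysin sequence the inclusion of a linking three-sphere of $C$ is a homology equivalence. The groups $H_k(Y,Y\setminus C)\isom H_{k-4}(C)$ vanish for $k\neq4,6$, and the generator in degree four has this three-sphere as its boundary. It follows that $Y$ is a simply connected homology sphere.
\end{proof}

\subsection{The conic bundle and its flip}

Consider the vector bundle $\ke=q_*L$ of rank two on $Y$. The norm $e\mapsto e\otimes\iota^*e$ is a quadratic form on $\ke$ with values in the line bundle $\Nm(L)$. Since $H^2(Y,\IZ)=0$, the group $\Pic(Y)$ is divisible. We choose a line bundle $R$ with $R^{\otimes2}\isom\Nm(L)$ and define
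\[
Z'=\bigl\{[e:k]\in\IP(\ke\oplus R):\Nm(e)=k^2\bigr\},\qquad D'=\{k=0\}\subset Z'.
\]
Let $f\colon Z'\to Y$ be the projection.

We let $\hT$ act on $\tilde Y$ and $L$ through $\IT$. The generating vector field on $\Nm(L)^\times$ lifts to the double cover $R^\times$, so $\hT$ also acts on $R$, and hence on $Z'$. Along $C$, the bundle $\ke=L|_{C_0}\oplus L|_{C_1}$ has $\hT$-weights $0$ and $2$, so $R$ has weight $1$. In particular,
\begin{equation}\label{eq: minus one}
(-1)\cdot[e:k]=[e:-k].
\end{equation}

\begin{prop}\label{prop: conic bundle}
In this situation:
\begin{enumerate}
\item The fourfold $Z'$ is smooth. The fibres of $f$ are smooth conics over $Y\setminus G$ and pairs of distinct lines over $G$.
\item The divisor $D'$ is equivariantly isomorphic to $\tilde Y$. Its normal bundle has $\hT$-weight $-1$ along $C_0$ and $\hT$-weight $1$ along $C_1$.
\item The curve $\Gamma\subset D'$ has normal bundle $\ko(-1)^{\oplus3}$ in $Z'$.
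\end{enumerate}
\end{prop}

\begin{proof}
Away from $G$, an element of $\ke$ is given by its values $e_0,e_1$ on the two sheets, and the equation is $e_0e_1=k^2$. Near a point of $G$ choose a holomorphic coordinate $z$ with $\iota^*z=-z$, so that $h=z^2$ is a coordinate on $Y$. In a frame of $L$ write $e=a+bz$. The equation becomes
\begin{equation}\label{eq: local conic}
a^2-hb^2=k^2,
\end{equation}
which proves (i).

Send a point of $\tilde Y$ to the line of those $e$ which vanish at it. This is an equivariant isomorphism onto $D'$; near $G$ its inverse is given by $z=-a/b$. Along $C_0$ we have $e_0=0$, and the normal coordinate $k/e_1$ has weight $-1$. Along $C_1$ the normal coordinate $k/e_0$ has weight $1$. This proves (ii).

Choose fibre coordinates $n$ and $n'$ of weights $-1$ and $1$ for $\kn_{D'/Z'}|_\Gamma$ over the two charts of $\Gamma$. The coordinate $v$ has $\hT$-weight $2$, so after rescaling
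\begin{equation}\label{eq: normal coordinate}
n'=vn .
\end{equation}
Thus this line bundle is $\ko(-1)$, and $\kn_{\Gamma/Z'}$ is an extension of $\ko(-1)$ by $\ko(-1)^{\oplus2}$. Every such extension splits.
\end{proof}

The exceptional divisor of the blow-up $\hat Z$ of $Z'$ along $\Gamma$ is $\Gamma\times\IP^2$, with normal bundle $\ko(-1,-1)$. By the criterion of Nakano and Fujiki \cite{Nak71, FN72}, the projection $\Gamma\times\IP^2\to\IP^2$ extends to a blow-down of $\hat Z$ onto a complex manifold.

\begin{defin}\label{def: Z}
Let $Z=Z(u)$ be this blow-down. We denote by $\Pi\isom\IP^2$ the image of the exceptional divisor and by $D\subset Z$ the strict transform of $D'$.
\end{defin}

So $Z$ is a compact complex fourfold with an action of $\hT$, we have $Z\setminus\Pi=Z'\setminus\Gamma$, and $\Pi$ has normal bundle $\ko(-1)^{\oplus2}$.

\section{Local computations}

We collect what we need about the geometry near $G$ and near $\Pi$.

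\subsection{Monodromy and normal bundle at $G$}

We regard $G\subset\tilde Y\isom D'$ also as a submanifold of $Z'$, and of $Z$. In \eqref{eq: local conic} it is the locus $a=k=h=0$, formed by the nodes of the singular conics.

\begin{lem}\label{lem: at G}
The monodromy along a $\IT$-orbit in $G\subset Y$ exchanges the two lines in the fibre of $f$. Moreover, $H^0(G,\kn_{G/Z})=0$.
\end{lem}

\begin{proof}
A path from $1$ to $-1$ in $\hT$ moves a point of $G$ once around its orbit, and by \eqref{eq: minus one} its endpoint exchanges the lines $k=\pm a$.

Let $\mathcal K$ be the kernel of $\ke|_G\to L|_G$. The normal coordinates $a/b$ and $k/b$ give
\[
\kn_{G/Z}\isom\Hom(\mathcal K,L|_G)\oplus\Hom(\mathcal K,R|_G).
\]
The first summand is $\kn_{G/D'}=\Omega$. The two summands have isomorphic squares, since $R^{\otimes2}|_G\isom L^{\otimes2}|_G$. A section of $\Omega^{\otimes2}$ is a holomorphic function $g$ on $\IC^2\setminus\{0\}$ with $g(By)=\beta^2g(y)$. It extends to $\IC^2$ and tends to zero at infinity, so it vanishes. Hence neither summand has a non-zero section.
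\end{proof}

\subsection{The circle action at $\Pi$}

\begin{prop}\label{prop: fixed data}
The divisor $D$ is smooth, and the following hold.
\begin{enumerate}
\item On $Z\setminus D$ the action of $\hT$ is semifree with a single fixed point $o$. The weights at $o$ are $(1,1,-1,-1)$.
\item On $D$ the action factors through a semifree action of $\IT$. Its fixed locus consists of the strict transforms $C_0^+$ and $C_1^+$ of $C_0$ and $C_1$. The normal bundle of $C_0^+$ in $D$ is $\ko\oplus\ko(-2)$, with $\IT$-weights $1$ and $-1$.
\item The bundle $\kn_{D/Z}$ has $\hT$-weight $-1$ along $C_0^+$ and $1$ along $C_1^+$.
\item The orbit space $D/\IT$ is a homotopy five-sphere.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq: chart Gamma} and \eqref{eq: normal coordinate}, the plane $\Pi$ has homogeneous coordinates $[w:\sigma_1:n]$ of $\hT$-weights $(-2,0,-1)$. Let $\ell=\{n=0\}$. The strict transform of $D'$ in $\hat Z$ is the pullback of $D$, and it meets the exceptional divisor transversally in $\Gamma\times\ell$. Hence $D$ cuts out the reduced line $\ell$ on $\Pi$. It follows that $D$ is smooth and that it is the Atiyah flop of $\tilde Y$ along $\Gamma$.

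The action on $Z'\setminus D'$ is free. Indeed, $-1$ has no fixed point there by \eqref{eq: minus one}. Any other non-trivial element can only fix points over $C$, and over $C$ the non-vanishing fibre coordinate $k/e_0$ has weight $1$. On $\Pi\setminus\ell$ the coordinates $w/n$ and $\sigma_1/n$ have weights $-1$ and $1$. At their origin $o$, the directions normal to $\Pi$ correspond to $n$ and $n'$. This proves (i).

By \eqref{eq: chart Gamma}, the flop $D$ is covered along $\ell$ by the two charts
\[
(\sigma_1,\ \sigma_1v,\ w/\sigma_1)\qquad\text{and}\qquad(\sigma_0,\ v'/\sigma_0,\ \sigma_0w').
\]
Both have $\IT$-weights $(0,1,-1)$, and their first axes are $C_0^+$ and $C_1^+$. Along $C_0^+$ the normal coordinates $v$ and $w$ have been replaced by $\sigma_1v$ and $w/\sigma_1$, which changes the degrees $(-1,-1)$ to $(0,-2)$. This proves (ii), and (iii) follows from Proposition~\ref{prop: conic bundle}\,(ii).

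Finally, $\Gamma/\IT$ and $\ell/\IT$ are arcs. Collapsing them does not change the homotopy types of $\tilde Y/\IT$ and $D/\IT$, and it produces the same space in both cases. So (iv) follows from Corollary~\ref{cor: spheres}.
\end{proof}

\section{Determining the topology of $Z$}

We read off the fundamental group and the cohomology groups from the conic bundle. They do not determine the smooth structure, so we then use the circle action to identify a neighbourhood of $D$ and its complement.

\subsection{The fundamental group and the integral cohomology}

\begin{prop}\label{prop: cohomology}
The manifold $Z$ is simply connected. The group $H^k(Z,\IZ)$ is infinite cyclic for $k=0,2,4,6,8$ and vanishes otherwise.
\end{prop}

\begin{proof}
Over $Y\setminus G$ the map $f$ is a $\IP^1$-bundle, so $\pi_1(Z')$ is a quotient of $\pi_1(Y\setminus G)$. As $Y$ is simply connected, this group is normally generated by a meridian of $G$. By \eqref{eq: local conic} there are local sections of $f$ across $G$, so the meridian is trivial in $\pi_1(Z')$. Thus $Z'$ is simply connected, and so are $\hat Z$ and $Z$.

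We have $f_*\IZ=\IZ$, and the only other non-zero direct image is $\mathcal R=R^2f_*\IZ$. Taking the total degree on a fibre gives an exact sequence
\[
0\longrightarrow\IZ^-_G\longrightarrow\mathcal R\longrightarrow\IZ_Y\longrightarrow0 .
\]
By Lemma~\ref{lem: at G}, the kernel $\IZ_G^-$ is the non-trivial local system of rank one on $G\isom S^3\times S^1$. Its cohomology is $\IZ/2$ in degrees one and four, and zero otherwise. A global section of $\mathcal R$ has the same degree on the two lines of a singular fibre, so its total degree is even. Hence the connecting map $H^0(Y,\IZ)\to H^1(G,\IZ_G^-)$ is onto. With Corollary~\ref{cor: spheres} we obtain
\[
H^0(Y,\mathcal R)\isom\IZ,\qquad H^1(Y,\mathcal R)=H^2(Y,\mathcal R)=0 .
\]
The Leray spectral sequence now gives $H^2(Z',\IZ)\isom\IZ$ and $H^3(Z',\IZ)=H^4(Z',\IZ)=0$. By universal coefficients and Poincar\'e duality, $Z'$ has the cohomology groups of $S^2\times S^6$. The claim follows by comparing the two blow-up formulas
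\[
H^k(Z')\oplus H^{k-2}(\Gamma)\oplus H^{k-4}(\Gamma)\isom H^k(\hat Z)\isom H^k(Z)\oplus H^{k-2}(\Pi).\qedhere
\]
\end{proof}

\subsection{A neighbourhood of $D$}

Our model is $\IP^4$ with the linear action of $\hT$ of weights $(1,1,-1,-1,0)$. Let $\IP^3$ be the hyperplane on which the last coordinate vanishes. The complement of a standard open tubular neighbourhood of $\IP^3$ is a closed ball $\mathbb B\subset\IC^4$, on which $\hT$ acts with weights $(1,1,-1,-1)$.

\begin{prop}\label{prop: neighbourhood}
An invariant tubular neighbourhood of $D$ in $Z$ is equivariantly diffeomorphic to one of $\IP^3$ in $\IP^4$.
\end{prop}

\begin{proof}
We begin with the orbit space of $D$. Let $\kn$ be the normal bundle of a fixed sphere, with the complex structure for which $\IT$ acts by scalars. The orbit space of its disc bundle is a three-disc bundle with boundary $\IP(\kn)$. In this way $D/\IT$ becomes a smooth manifold containing the link $C_0^+\cup C_1^+$. By Proposition~\ref{prop: fixed data}\,(iv) and \cite{KM63, Sma62}, it is diffeomorphic to $S^5$.

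Let $\mu_i$ generate $H^2(S^5\setminus C_i^+,\IZ)$. The circle bundle over the complement of the link restricts to the Hopf bundle on each linking sphere, so its Euler class is $e=\pm\mu_0\pm\mu_1$. We have $\mu_i^2=0$, and the degree of $\mu_1$ on $C_0^+$ is the linking number $\mathrm{lk}$. Evaluating $e^2$ on the boundary $\IP(\kn)$ of the tube around $C_0^+$ therefore gives $\pm2\,\mathrm{lk}$. On the other hand, $e$ restricts to the tautological class of $\IP(\kn)$, whose square is $\pm\deg\kn$. By Proposition~\ref{prop: fixed data}\,(ii) we have $\kn=\ko\oplus\overline{\ko(-2)}$. Hence $\mathrm{lk}=\pm1$.

By Haefliger's theorem \cite{Hae61}, homotopic embeddings of $S^2$ into a simply connected five-manifold are isotopic. We apply this first to $C_0^+$ in $S^5$ and then to $C_1^+$ in the complement of $C_0^+$. It follows that our link is the Hopf link, formed by the unit spheres of the two summands of $\IR^3\oplus\IR^3$.

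The action of $\IT$ on $\IP^3$ has weights $(1,1,0,0)$. Its orbit space is the join of the two fixed lines, so it also yields the Hopf link. Reflections in the two summands change the signs of $\mu_0$ and $\mu_1$ independently. Thus there is a diffeomorphism $D/\IT\to\IP^3/\IT$ which respects the links and the Euler classes.

It lifts to an equivariant diffeomorphism by a standard argument (compare \cite{Lev73}), which we recall. By uniqueness of tubular neighbourhoods, we may assume that it is a linear isometry on each tube. It preserves the Euler class, and with it the orientation of the fibres. So on each tube it is induced by a unitary isomorphism $\kn\otimes\Lambda\to\kn'$, where $\kn'$ is the corresponding normal bundle in $\IP^3$ and $\Lambda$ is some line bundle. Since the Euler classes agree, $\Lambda$ is trivial, and we get a lift over the tubes. There is also a lift over the exterior, because circle bundles are classified by their Euler classes. On each boundary component the two lifts differ by a map $\IP(\kn)\to\IT$. Such a map is null-homotopic, so we can correct the second lift in a collar. Thus $D\isom\IP^3$ equivariantly.

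Equivariant complex line bundles on $\IP^3$ are classified by their first Chern class in $H^2_{\hT}(\IP^3,\IZ)\isom\IZ^2$ \cite{HY76}, and this class is determined by the weights along the two fixed lines. These weights are $-1$ and $1$ both for $\kn_{D/Z}$ and for $\kn_{\IP^3/\IP^4}$. So the two bundles are equivariantly isomorphic or conjugate, and their disc bundles are equivariantly diffeomorphic.
\end{proof}

\subsection{The complement of $D$}

Let $V\subset Z$ be the complement of an open invariant tubular neighbourhood of $D$.

\begin{prop}\label{prop: complement}
The manifold $V$ is equivariantly diffeomorphic to $\mathbb B$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop: neighbourhood}, the class of $D$ restricts to a generator of the ring $H^*(D,\IZ)$. So $H^k(Z,\IZ)\to H^k(D,\IZ)$ is onto, and by Proposition~\ref{prop: cohomology} it is an isomorphism for $k\leq7$. Hence $H_{8-k}(V)\isom H^k(Z,D)=0$ for $k\leq7$. Since $\partial V\isom S^7$, the Seifert--van Kampen theorem gives $\pi_1(V)=\pi_1(Z)=1$. Thus $V$ is contractible.

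Remove from $V$ a small invariant open ball around $o$. By Proposition~\ref{prop: fixed data}\,(i), the closure of this ball is a copy of $\mathbb B$, and what remains is an $h$-cobordism between seven-spheres with a free circle action. By the homotopy exact sequence, its orbit space is a simply connected $h$-cobordism of dimension seven. This is a product by \cite{Sma62}, and a connection lifts the product structure to the circle bundle.
\end{proof}

It remains to exclude that the gluing of the two pieces contributes an exotic eight-sphere.

\begin{lem}\label{lem: gluing}
Every equivariant diffeomorphism $\vartheta$ of $\partial\mathbb B=S^7$ extends to a diffeomorphism of $\mathbb B$.
\end{lem}

\begin{proof}
After conjugating two coordinates, the action is the Hopf action. The diffeomorphism of $\IP^3$ induced by $\vartheta$ preserves the Euler class. It is therefore homotopic to the identity, because $\IP^3$ is the $7$-skeleton of $\IP^\infty$. A homotopy defines a homotopy self-equivalence $\Theta$ of $\IP^3\times[0,1]$ which is a diffeomorphism on the boundary. Cover $\Theta$ by a bundle map $\tilde\Theta$ of $S^7\times[0,1]$ which equals $\vartheta$ at one end. Since every map $\IP^3\to S^1$ is null-homotopic, we can arrange that $\tilde\Theta$ is the identity at the other end.

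We apply the smooth surgery exact sequence relative to the boundary \cite[Chapter~10]{Wal99}. The normal invariant of $\Theta$ lies in $[(\IP^3\times[0,1])/\partial,\,\mathrm{G}/\mathrm{O}]$. This set is trivial, because the relative cells have dimensions $1,3,5,7$ and the homotopy groups of $\mathrm{G}/\mathrm{O}$ vanish in these degrees. The normal invariant of $\tilde\Theta$ is the pullback of that of $\Theta$, so it is trivial too. As $L_9(\IZ)=0$, the map $\tilde\Theta$ is homotopic to a diffeomorphism relative to the boundary. Using this diffeomorphism on a collar of $\partial\mathbb B$, and the identity inside, gives the extension.
\end{proof}

\section{Conclusions}\label{sec: conclusions}

We can now assemble the proof of the theorem from the introduction.

\begin{thm}\label{thm: main}
For every $u$ in a sufficiently small punctured disc, the fourfold $Z(u)$ of Definition~\ref{def: Z} is diffeomorphic to $\IP^4$, and its first Chern class generates $H^2(Z(u),\IZ)$. In particular, $Z(u)$ is not K\"ahler, and it is neither biholomorphic nor deformation equivalent to $\IP^4$. The $Z(u)$ represent uncountably many biholomorphism classes.
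\end{thm}

\begin{proof}
By Propositions~\ref{prop: neighbourhood} and~\ref{prop: complement}, the manifold $Z(u)$ is obtained from $\IP^4$ by cutting out $\mathbb B$ and gluing it back along an equivariant diffeomorphism of its boundary. By Lemma~\ref{lem: gluing} it is diffeomorphic to $\IP^4$.

The plane $\Pi$ has normal bundle $\ko(-1)^{\oplus2}$, so $c_1(Z(u))$ has degree $3-2=1$ on a line in $\Pi$. It is therefore a generator, whereas $c_1(\IP^4)$ is divisible by five. This divisibility is invariant under deformation. A compact K\"ahler manifold diffeomorphic to $\IP^4$ is biholomorphic to it \cite{HK57, Yau77}, so $Z(u)$ is not K\"ahler.

By Lemma~\ref{lem: at G}, the Hopf surface $G=G(u)$ is an isolated point of the Douady space of $Z(u)$. That space has only countably many components \cite{Fuj79}. So a single biholomorphism class of fourfolds accounts for only countably many isomorphism classes of surfaces $G(u)$. An isomorphism between such Hopf surfaces lifts to an automorphism of $\IC^2$ which fixes the origin and conjugates the expanding generators. Hence $G(u)$ determines
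\[
\det B=\exp\bigl(-\varpi(4\pi iN+\operatorname{tr}A)\bigr).
\]
Here we keep $A$ fixed, $N$ is an integer, $|\det B|>1$, and $u\phi_p=e^{-2\pi i/\varpi}$. Thus each value of $\det B$ occurs for at most countably many $u$, which proves the last assertion.
\end{proof}

\begin{rem}
Put $x=c_1(Z)$. Since $\Pi^2=1$, we have $x^4=1$. The Pontryagin classes and the Euler number of $\IP^4$ then give
\[
c(Z)=1+x-2x^2+2x^3+5x^4,\qquad\chi(Z,\ko_Z)=0 .
\]
We do not know whether $\IP^4$ has an exotic complex structure with $c_1$ equal to $5$ or $25$ times a generator. Hirzebruch's question also remains open for $n=5$ and for $n\geq7$.
\end{rem}

\end{document}
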